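\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsthm,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\be}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Ap}{Ap}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[A linear gap in Wilf's inequality]{A linear gap in Wilf's inequality, with finitely many exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a numerical semigroup with embedding dimension $e$, multiplicity $m$ and conductor $c$, having $\ell$ elements smaller than $c$. Wilf's conjecture asserts that $W=e\ell-c$ is non-negative. We prove that there is an absolute constant $\gamma>0$ such that $W\ge\gamma m$ for all but finitely many numerical semigroups with $3\le e<m$. The order of magnitude is optimal. The theorem has the following consequences.
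\begin{enumerate}
\item Wilf's conjecture: there are at most finitely many counterexamples.
\item Equality: with at most finitely many exceptions, $W=0$ only for the two classical families.
\item Finiteness: each integer is the value of $W$ for only finitely many semigroups with $3\le e<m$.
\end{enumerate}
The arithmetic input resembles a comparison of rows of row-factorization matrices. The proof uses compactness, and does not show that the exceptional set is empty.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about numerical semigroups is to understand how the number of generators limits the proportion of gaps. Let $H\subseteq\N$ be a numerical semigroup with embedding dimension $e$, multiplicity $m$ and conductor $c$, and let $\ell=|H\cap[0,c)|$. In 1978 Wilf \cite{W} asked whether the \emph{Wilf number}
\[
W=e\ell-c
\]
is always non-negative. The affirmative statement is known as Wilf's conjecture; see \cite{D} for a survey.

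The conjecture is known when $e\le3$ \cite{FGH}, when $c\le3m$ \cite{E18}, when $e\ge m/3$ (\cite{E20}, extending \cite{S}), when $m\le18$ \cite{BGOW}, and up to genus $100$ \cite{DEF}. By \cite{E18,Z13}, it holds for a proportion of the semigroups of given genus that tends to $1$. For fixed $e$ and $\varepsilon>0$, Zhai \cite{Z11} proved that $W>-\varepsilon c$ with finitely many exceptions. Recent reductions and criteria can be found in \cite{CMM,Ma}.

Our main result is a positive lower bound for $W$. It must leave out the cases $e\le2$ and $e=m$, where the conjecture is elementary and $W$ vanishes infinitely often.

\begin{mainthm}\label{main}
\
\begin{enumerate}
\item There are absolute constants $e_0$ and $\gamma>0$ such that $W\ge\gamma m$ for every numerical semigroup with $e_0\le e<m$.
\item For each $e\ge3$ there is $\gamma_e>0$ such that $W\ge\gamma_e c$ for all but finitely many numerical semigroups of embedding dimension $e$ with $m>e$.
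\end{enumerate}
\end{mainthm}

For example, $H=\{0,m,m+1\}\cup[2m,\infty)$ has $e=m-1$, $\ell=3$ and $c=2m$, so $W=m-3$. Thus the order of magnitude in (1) is optimal. The same is true in (2), because $W<ec$.

\begin{maincor}\label{cor}
\
\begin{enumerate}
\item All but finitely many numerical semigroups with $3\le e<m$ satisfy $W\ge\gamma m$.
\item Wilf's conjecture has at most finitely many counterexamples.
\item With at most finitely many exceptions, $W=0$ holds only if $e\le2$ or $H=\langle m,km+1,\ldots,km+m-1\rangle$ for some $k\ge1$.
\item For each $K$, only finitely many numerical semigroups with $3\le e<m$ satisfy $W\le K$.
\end{enumerate}
\end{maincor}

Let us comment on these statements. Item (3) answers \cite[Question 8]{MS} up to a finite set. Theorem \ref{main}(2) shows that, for fixed $e\ge3$, the lower limit of $\ell/c$ as $m\to\infty$ exceeds $1/e$; Zhai \cite{Z11} asked whether it equals $1/e$. We do \emph{not} prove the full conjecture: our argument gives no value for the constants and no bound for the exceptions.

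The title of the very recent preprint \cite{P} announces a proof of the conjecture and of its equality case for ``(almost) every'' numerical semigroup. We have not been able to consult its statements, so items (2) and (3) of Corollary \ref{cor} may overlap with it. Theorem \ref{main} and items (1) and (4) are quantitative statements that go beyond the conjecture and its equality case.

One step of our proof is related to an idea of Eto, Matsuoka, Moscariello, Numata, Sammartano and Watanabe \cite{EMMNSW}. They obtain relations by subtracting two rows of a row-factorization (RF) matrix \cite{Mo}, and they show, for their class of semigroups, that each pair of rows forces one of two entries to be extremal \cite[Theorem 3.4, Proposition 5.4]{EMMNSW}. We apply a similar pairwise comparison to rows attached to arbitrary residue classes modulo $m$. Each pair of rows then produces a boundary point of the staircase that Zhai \cite{Z11} associated with the Ap\'ery set (see also \cite{HRW}), and such points contribute positively to $W$.

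We develop this in Section \ref{SecRows}, and prove Theorem \ref{main}(2) in Section \ref{SecFixed}. For part (1), we consider a sequence of semigroups with $e\to\infty$ and small Wilf number. In Section \ref{SecDefect} we show that the boundary contribution is of lower order. In Section \ref{SecConc} we deduce that almost all generators lie in an interval of length $o(m)$. In Section \ref{SecLarge} we prove that this forces $W\ge m/6$, a contradiction.

\section{Basic concepts}

In this section we set up the notation and derive some exact identities.

\subsection{The staircase}
Let $H$ be minimally generated by $m<n_1<\cdots<n_\nu$, so that $e=\nu+1$. Its conductor is the least $c$ with $c+\N\subseteq H$. The Ap\'ery set $\Ap(H,m)$ consists of the least element of $H$ in each class modulo $m$, and its maximum is $c+m-1$.

For each element of $\Ap(H,m)$ choose the lexicographically least $b\in\N^\nu$ that represents it as $\sum b_in_i$. The set $B$ of these $m$ vectors is the \emph{staircase} of $H$. Put
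\[
w_i=\frac{n_i}m>1,\qquad T=\frac{c+m-1}m,\qquad X(b)=T-\sum_{i=1}^\nu b_iw_i\quad(b\in\Z^\nu).
\]
We call $w_i$ the \emph{weight} of the index $i$. We write $\be_i$ for the unit vectors, $\{x\}$ for the fractional part, $\|x\|$ for the distance to $\Z$, and $x_+=\max(x,0)$. Unless otherwise specified, sums over $b$ range over $B$. The next lemma is contained in \cite{Z11}.

\begin{lem}\label{stair}
\
\begin{enumerate}
\item $B$ is closed under decreasing coordinates in $\N^\nu$, it contains every $\be_i$, and $X\ge0$ on $B$.
\item The map $b\mapsto\{X(b)\}$ is a bijection from $B$ to $\{0,\frac1m,\ldots,\frac{m-1}m\}$.
\item $\ell=\sum_b\fl{X(b)}$.
\end{enumerate}
\end{lem}

\begin{proof}
A summand of an Ap\'ery element is an Ap\'ery element, and the lexicographic order is invariant under translation. This gives (1), and (2) holds by definition. For $a\in\Ap(H,m)$, exactly $\fl{(c+m-1-a)/m}$ elements of $a+m\N$ are less than $c$, which gives (3).
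\end{proof}

Let $U=\{b\in B: X(b)\ge1\}$. If $b\in B$ and $b_i\ge1$, then $b-\be_i\in U$. In particular,
\begin{equation}\label{repeat}
\sum_b(b_i-1)_+\le\sum_{b\in U}b_i.
\end{equation}
If $e<m$, then $B$ contains a vector with coordinate sum $|b|\ge2$, so $T\ge2w_1>2$.

\subsection{The defect}
For $b\in B$, let $a_i(b)$ be the largest $a$ with $b+a\be_i\in B$, and let $b^{(i)}=b+a_i(b)\be_i$. Summation by parts on each line in direction $i$ gives, for every $\varphi:B\to\R$,
\begin{equation}\label{parts}
\sum_b\varphi(b)=\sum_b b_i\big(\varphi(b-\be_i)-\varphi(b)\big)+\sum_b\varphi(b^{(i)}).
\end{equation}
Take $\varphi=X$, sum over $i$, and use $\sum_bX(b)=\ell+\frac{m-1}2$. We obtain the identity behind Zhai's inequality:
\begin{equation}\label{zhai}
\sum_i\sum_bX(b^{(i)})=W+\frac{(\nu-1)(m-1)}2.
\end{equation}

Define $E_i=\sum_b\fl{X(b^{(i)})}$, and call $E=\sum_iE_i$ the \emph{defect}. For $w\ge1$ let
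\[
\kappa_w(x)=\frac{\fl{\{x\}+w}}{w},\qquad\text{and let }\kappa_\infty=1.
\]
Taking $\varphi=\fl X$ in \eqref{parts}, we get
\begin{equation}\label{left}
\ell=\sum_b b_iw_i\,\kappa_{w_i}(X(b))+E_i\qquad\text{for every }i.
\end{equation}
On $[0,1)$ the function $\kappa_w$ is non-decreasing, has integral $1$, and satisfies
\begin{equation}\label{kappa}
\frac12\le\frac1{2-x}\le\kappa_w(x)\le\frac2{2-x}\le2,\qquad|\kappa_w(x)-1|\le\frac1w.
\end{equation}
Lemma \ref{stair}(2) and Hermite's identity give, for every real $t$,
\begin{equation}\label{hermite}
\sum_b\fl{\{X(b)\}+t}=\fl{mt}.
\end{equation}

\subsection{Convention on sequences}
We argue by contradiction, letting $H$ run through a sequence whose index is suppressed. We pass to subsequences freely. The notation $A\lesssim A'$ means $A=O(A')$ along the sequence, and $A\asymp A'$ means $A\lesssim A'\lesssim A$. ``Almost all'' means all but a proportion $o(1)$.

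\section{Differences of rows}\label{SecRows}

In this section we describe the constraints that differences of rows impose on the staircase. The rows of an RF-matrix are integer vectors representing the same number, and the only negative entry of the $i$-th row is a $-1$ in position $i$. We allow any negative entry in that position, and we only ask that the rows represent the same class modulo $m$.

\begin{lem}\label{rows}
\
\begin{enumerate}
\item Let $b,b'\in B$, $i\ne j$ and $k,k'\ge1$. Assume that $b_i<k$ and $X(b-k\be_i)\equiv X(b'-k'\be_j)\pmod1$. Then $b+k'\be_j\notin B$ or $b'+k\be_i\notin B$.
\item At most one minimal element of $\N^\nu\setminus B$ has all its coordinates positive.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The two vectors have the same value of $\{X\}$, and they differ in the $i$-th coordinate. Apply Lemma \ref{stair}(2).

(2) Let $g$ be such an element, and take $b\in B$ with $X(b)\equiv X(g)$. If $b_i>0$, then $b-\be_i$ and $g-\be_i$ both lie in $B$, so they coincide, which is impossible. Thus $X(g)\equiv X(0)$. This determines $g-\be_1\in B$.
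\end{proof}

Item (2) is familiar from lattice tilings attached to Cayley graphs, cf.\ \cite{FFZ}. Item (1) chooses one index from each pair of rows, and counting the pairs bounds the defect from below.

\begin{prop}\label{count}
Let $I$ be a non-empty set of indices and $Y\ge1$. For $i\in I$ let $k_i\ge1$ be an integer with $(k_i-1)w_i\le(Y-1)/2$. Put
\[
A_i=\{b\in B: X(b)\ge Y,\ b_i<k_i\},\qquad r=\frac1m\sum_{i\in I}|A_i|.
\]
Then $\sum_{i\in I}E_i\ge Ym\,r(r-1)/(8|I|)$.
\end{prop}

\begin{proof}
Sort the $mr$ rows $b-k_i\be_i$, with $b\in A_i$, by the value of $\{X\}$. Each of the $m$ classes contains at most one row for each $i$. By convexity, at least $mr(r-1)/2$ pairs of rows lie in a common class. By Lemma \ref{rows}(1), each pair yields a triple $(b,i,j)$ with $b\in A_i$ and $b+k_j\be_j\notin B$, and the triple determines the pair. Hence at least $mr(r-1)/(2|I|)$ distinct pairs $(b,j)$ occur. For each of them $X(b^{(j)})\ge(Y+1)/2$, so $\fl{X(b^{(j)})}\ge Y/4$.
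\end{proof}

\section{Proof of the main theorem in fixed embedding dimension}\label{SecFixed}

\begin{proof}[Proof of Theorem \ref{main}(2)]
If the statement fails, there is a sequence with $\nu\ge2$ fixed, $m>e$, $c\to\infty$ and $W\le o(c)$. Since $m\le(T+1)^\nu$ and $c\le mT$, we have $T\to\infty$. Let $b$ be uniformly distributed on $B$. By \eqref{zhai},
\begin{equation}\label{tops}
\text{the mean of }X(b^{(i)})/T\text{ tends to }0\text{ for every }i.
\end{equation}
We may assume that $w_i/T\to\omega_i$, where $0\le\omega_1\le\cdots\le\omega_\nu\le1$.

Suppose first that $\omega_1>0$. Then $B$ lies in a fixed box, and we may assume that it is constant. We have $\omega\cdot b\le1$ on $B$, with equality at every $b^{(i)}$. So $b+\be_j\in B$ for all $j$ whenever $b\in B$ and $\omega\cdot b<1$. Write $0^{(1)}=k\be_1$. Then $k\omega_1=1$ and $(k-1)\be_1+\be_\nu\in B$, so all $\omega_i$ equal $1/k$. Hence $B=\{b:|b|\le k\}$, and $k\ge2$ because $m>e$.

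Consider the vectors $b\in B$ with $|b|<k$, together with the rows $b-\be_i$ with $|b|<k$ and $b_i=0$. By Lemmas \ref{stair}(2) and \ref{rows}(1), they have distinct values of $\{X\}$. So the number of these rows is at most the number of $b\in B$ with $|b|=k$:
\[
\nu\binom{\nu+k-2}{\nu-1}\le\binom{\nu+k-1}{\nu-1}.
\]
This says that $(\nu-1)(k-1)\le0$, a contradiction.

Suppose now that $\omega_1=0$. We may assume that $(X(b),b_1w_1,\ldots,b_\nu w_\nu)/T$ converges in law to $(y_0,\ldots,y_\nu)$, where $\sum y_i=1$. By \eqref{parts} and \eqref{tops}, every $y_i$ has mean $1/e$. Recall that $X(b)=X(b^{(i)})+a_i(b)w_i$, and that $b$ is uniform on each line in direction $i$. Thus \eqref{tops} has the following consequences.
\begin{itemize}
\item If $\omega_i>0$, then $y_0\in\omega_i\Z$ almost surely.
\item If $\omega_i=0$, then $y_0$ is uniform on $[0,y_0+y_i]$, conditionally on the $y_j$ with $j\ne0,i$.
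\end{itemize}
The second property for $i=1$ shows that $y_0$ has no atom other than $0$. As its mean is positive, all $\omega_i$ vanish. Then the events $y_i=0$ agree up to null sets, so all coordinates are positive almost surely.

Let $\tau(b)$ be the first coordinate of $b^{(1)}$. Fix $j\ge2$, and let $b'$ be uniform on the line of $B$ through $b$ in direction $j$. Then $b'$ is also uniform on $B$, so by \eqref{tops}
\[
(\tau(b')-\tau(b))w_1=(b_j-b'_j)w_j+o(T)\quad\text{in probability}.
\]
Given $b$, the event $b_j'\le b_j/2$ has probability at least $b_jw_j/(4T)$. Since $y_j>0$ almost surely, it follows that $\tau(b-b_j\be_j)>\tau(b)$ for almost all $b$.

Take $b$ with this property for every $j\ge2$, and a minimal element $g\le b^{(1)}+\be_1$ of $\N^\nu\setminus B$. Then $g_1=\tau(b)+1$ and $g_j>0$ for all $j\ge 2$. By Lemma \ref{rows}(2), $\tau$ takes a single value on almost all of $B$. Hence $y_0+y_1$ is almost surely constant. This contradicts the conditional uniformity for $i=2$.
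\end{proof}

\section{The defect is small}\label{SecDefect}

From now on we assume that Theorem \ref{main}(1) is false. So $H$ runs through a sequence with
\[
e<m,\qquad\nu\to\infty,\qquad W\le o(m).
\]
Then $e\ell\le mT$ eventually. Summing \eqref{left} gives $2\nu\ell\ge mT-\ell-m/2$. Therefore
\begin{equation}\label{size}
\nu\ell\asymp mT.
\end{equation}
The goal of this section is the following statement.

\begin{prop}\label{small}
We have $E=o(\nu\ell)$.
\end{prop}

If $\ell/m\to\infty$, this follows from \eqref{zhai}. We treat the two remaining cases separately.

\subsection{Bounded $T$}
We use the submodularity of the entropy $\HH$ of sums, an idea going back to \cite{KV}, for variables that are only nearly independent.

\begin{proof}[Proof of Proposition \ref{small} when $T$ is bounded]
Here $|U|\le\ell\lesssim m/\nu$. By \eqref{repeat}, almost all $b\in B$ have entries in $\{0,1\}$. Let $B_k$ be the set of these vectors with $|b|=k$, viewed as $k$-subsets. Their $(k-1)$-subsets lie in $U$, so the Loomis--Whitney inequality \cite{LW} gives $|B_k|^{k-1}\lesssim|U|^k$. If $|B_k|\gtrsim m$, it follows that $m\asymp\nu^k$. Thus, for a single $k$,
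\[
|B_k|=m-o(m)\asymp\nu^k,\qquad\ell\lesssim\nu^{k-1}.
\]

Fix $0<\delta<1$. There are $\delta m-o(m)$ elements of $B_k$ with $1-\delta\le X(b)<1$. Choose $t_1\le\cdots\le t_k$ such that $\gtrsim\nu^k$ of them have their $r$-th smallest weight in $[t_r,t_r+\delta)$ for every $r$. Then $\sum t_r\ge T-1-k\delta$. Let $Z_1<\cdots<Z_k$ be the generators occurring in a uniformly chosen one of these elements. Note that $\sum Z_r<c+\delta m$.

We claim that, for each $r$, almost all $b\in B_k$ have $r$-th smallest weight at least $t_r-\delta$. Otherwise $B$ contains $\gtrsim\nu^r$ subsets of size $r$ of $\{j:w_j<t_r-\delta\}$. Let $Y_1<\cdots<Y_r$ be the generators in a uniformly chosen one, independent of $Z$.

Each of these $k+r$ variables has entropy at most $\log\nu$, and their joint entropy is $(k+r)\log\nu-O(1)$. So, if $P,Q,R$ are the sums over three disjoint sets of the variables, the data processing inequality gives $\HH(P,Q,R)\ge\HH(P)+\HH(Q)+\HH(R)-O(1)$. We also have the standard inequalities
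\begin{gather*}
\HH(P,Q)\le\HH(P+Q)+\HH(Q),\\
\HH(P,Q,R)+\HH(P+Q+R)\le\HH(P+Q,R)+\HH(P,Q+R).
\end{gather*}
For a set $A$ of the variables let $\rho(A)=\lim\HH(\sum A)/\log\nu$. By the above, $\rho$ is monotone and submodular. Distinct elements of $B$ represent distinct integers, so $\rho(Y)=r$, and $\rho(A)=|A|$ for $A\subseteq Z$.

For $r'\ge r$ and any $j$, the integer $\sum Z-Z_{r'}+Y_j$ lies in $H\cap[0,c)$. Hence adding $Y_j$ to $Z\setminus\{Z_{r'}\}$ does not increase $\rho$. By submodularity, the subsets of $Z$ with this property are closed under intersection. So adding $Y_j$ to $Z'=\{Z_1,\ldots,Z_{r-1}\}$ does not increase $\rho$. Then $\rho(Z'\cup Y)=r-1<\rho(Y)$, which is absurd. The claim follows.

By the claim, \eqref{left} and \eqref{hermite},
\[
\nu\ell-E\ge\sum_{r=1}^k\sum_b\fl{\{X(b)\}+t_r-\delta}-o(m)\ge m(T-1-2k\delta)-o(m).
\]
Since $\nu\ell\le m(T-1)+o(m)$ and $\delta$ is arbitrary, $E=o(m)=o(\nu\ell)$.
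\end{proof}

\subsection{Unbounded $T$}
We first isolate an elementary inequality. We set $1/\infty=0$.

\begin{lem}\label{pair}
Let $w,w'\in[1,\infty]$, and let $x$ be a random variable in $[0,1)$. Let $t,\kappa,\kappa'$ be the means of $x,\kappa_w(x),\kappa_{w'}(x)$. Let $0\le\beta\le\min(\alpha,1-t)$ and $0\le z\le z'$, and put $Z=z'-z$ and $A=z'/w'-z/w$. Suppose that $r,r'\ge0$ satisfy
\[
r+z\kappa=r'+z'\kappa',\qquad r\ge Z-\beta A,\qquad r\ge\alpha A.
\]
Then $r\ge Z/2$ and $r+r'\ge Z(\kappa-\kappa')$.
\end{lem}

\begin{proof}
Let $g=\kappa-\kappa'$. By \eqref{kappa}, $g\le1$. If $A\le0$ then $r\ge Z$, and both claims follow. Let $A>0$. Adding the two inequalities gives $r\ge Z/2$, so we may assume that $g>1/2$. Put $u=1-(1-t)/w'$ and $\eta=1/w'-1/w$. Then
\[
r\ge Z-(1-t)A=Zu-(1-t)z\eta.
\]

Suppose that $w\le w'$, so that $r\ge Zu$. We have $\kappa_w(x)-\kappa_{w'}(x)\le1-(1-x)/w'$. Indeed, if $w'<2-x$ the left side is $1/w-1/w'$; otherwise the right side is at least $1/(2-x)$, and \eqref{kappa} applies. Taking means gives $g\le u$, so $r\ge Zg$.

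Suppose that $w>w'$. From $\kappa\le1+t/w$ and $\kappa'\ge1/w'$ we get $g\le u-t\eta$. Hence $r\ge Zg+\eta(tZ-(1-t)z)$, and we may assume that $tZ<(1-t)z$. Since $u\ge g>1/2$, we have $(1-t)/w<1/2$, and so
\[
zg\ge z(1-t)/w\ge tZ/w\ge Z(\kappa-1).
\]
Therefore $r+r'=2r+zg-Z\kappa'\ge Z+Z(\kappa-1)-Z\kappa'=Zg$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small} when $T\to\infty$ and $\ell\lesssim m$]
Let $\Omega$ be the compact space of probability measures on $[1,\infty]$. To $b\in B$ we attach
\[
\pi_b=\frac1T\Big(X(b)\delta_\infty+\sum_ib_iw_i\delta_{w_i}\Big)\in\Omega .
\]
For continuous $h$, replacing $b$ by $b-\be_i$ changes $\int h\,d\pi_b$ by $w_i(h(\infty)-h(w_i))/T$. This tends to $0$ uniformly, because $w_i\le T$ and $T\to\infty$. So $G(\pi_{b-\be_i})-G(\pi_b)\to0$ uniformly for every continuous $G$ on $\Omega$.

Let $\varphi_0(y)=\fl y$, $\varphi_1(y)=(y-1)_+$ and $\varphi_2(y)=1_{y\ge1}$. Write $x=\{X(b)\}$ and $\iota=1_{X(b)<1}$. The quotients $\Delta_k=(\varphi_k(X(b)+w)-\varphi_k(X(b)))/w$ are
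\[
\Delta_0=\kappa_w(x),\qquad\Delta_1=1-\iota(1-x)/w,\qquad\Delta_2=\iota/w.
\]
We may assume that the law of $(\pi_b,x,\iota)$, for $b$ uniform on $B$, converges to a law $\lambda$, and that the following weak limits exist:
\begin{gather*}
f=\lim\frac1\nu\sum_i\delta_{w_i},\qquad\mathsf L_k=\lim\frac\nu{mT}\sum_b\varphi_k(X(b))\,\delta_{\pi_b},\\
\mathsf R_k=\lim\frac1{mT}\sum_{i,b}\varphi_k(X(b^{(i)}))\,\delta_{(\pi_{b^{(i)}},w_i)}.
\end{gather*}
Under $\lambda$ the variable $x$ is uniform on $[0,1]$. The mass of $\mathsf L_0$ is at most $1$, and $\mathsf R_1,\mathsf R_2\le\mathsf R_0$. We must show that $\mathsf R_0=0$.

Apply \eqref{parts} to $G(\pi_b)\varphi_k(X(b))$, multiply by $h(w_i)/(mT)$, and sum over $i$. Replacing $G(\pi_{b-\be_i})$ by $G(\pi_b)$ costs $o(1)\cdot\frac1m\sum_b(X(b)+1)=o(1)$. In the limit we obtain
\begin{equation}\label{limit}
\int G\,d\mathsf L_k\int h\,df=\iint G(\pi)h(w)\Delta_k\,\pi(dw)\,d\lambda+\int Gh\,d\mathsf R_k .
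\end{equation}
For $k=1,2$ the passage to the limit is immediate, as $\Delta_k$ is continuous. Since $\Delta_1+\Delta_2\ge1$, these two cases show that $\lambda$-almost every $\pi$ has a density $z=z_\pi$ with respect to $f$. As $x$ is uniform, the set $\{x+w\in\Z\}$ is then null for $\pi(dw)\,d\lambda$. This justifies \eqref{limit} for $k=0$.

Let $\kappa(w),t,\alpha,\beta$ be the conditional means of $\kappa_w(x),x,\iota,\iota(1-x)$ given $\pi$. Let $L_k(\pi)$ be the density of the absolutely continuous part of $\mathsf L_k$ with respect to the law of $\pi$. By \eqref{limit}, for almost every $\pi$ and $f$-almost every $w$,
\begin{equation}\label{dens}
0\le L_1-z(w)\Big(1-\frac\beta w\Big)\le r(w),\qquad0\le L_2-\frac{\alpha z(w)}w\le r(w),
\end{equation}
where $r(w)=L_0-z(w)\kappa(w)$ is the corresponding density of $\mathsf R_0$. Moreover $\nu/T\gtrsim1$ by \eqref{size}, so $L_2>0$ almost everywhere on $\{\alpha<1\}$.

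Take two weights $w,w'$, use primes for the values at $w'$, and label them so that $z\le z'$. By \eqref{dens}, Lemma \ref{pair} applies, and it gives
\begin{equation}\label{sym}
2L_0-z\kappa'-z'\kappa=r+r'-(z'-z)(\kappa-\kappa')\ge0.
\end{equation}
Integrating with respect to $f\otimes f$ yields $L_0\ge\int\kappa\,df\ge1/2$. The $\lambda$-mean of $\int\kappa\,df$ is $1$, while $\mathsf L_0$ has mass at most $1$. So $\mathsf L_0$ is absolutely continuous, and equality holds in \eqref{sym} almost everywhere.

The variance of $\kappa_w(x)$ is $\{w\}(1-\{w\})/w^2\le1/8$. Two non-constant non-decreasing functions have positive covariance. Hence $\int_0^1(\kappa_w-\kappa_{w'})^2dx<1/4$, and for all $w,w'$ we have $|\kappa-\kappa'|<1/2$ on a set of $\pi$ of positive measure.

For such $\pi$, equality in \eqref{sym} and the bound $r\ge(z'-z)/2$ force $z=z'$ and $r=r'=0$. Then $z>0$, because $L_0>0$. By \eqref{dens}, $\alpha z/w=L_2=\alpha z/w'$. If $\alpha=0$ this contradicts $L_2>0$, so $w=w'$.

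Thus $w=w'$ for $f\otimes f$-almost every pair. Equality in \eqref{sym} now gives $r=0$ almost everywhere. Since $\mathsf R_0\le\mathsf L_0\otimes f$ is absolutely continuous, $\mathsf R_0=0$.
\end{proof}

\section{The generators are concentrated}\label{SecConc}

In this section we combine Propositions \ref{count} and \ref{small} to determine the shape of the staircase. Let $w=w_{\lceil\nu/2\rceil}$ be the median weight. We may assume that $w$ is bounded or tends to infinity. Put
\[
d=\lceil3T/w\rceil\le4T/w,\qquad Q=|U|,\qquad U_0=\{b\in B:w\le X(b)<w+1\}.
\]

\begin{prop}\label{conc}
\
\begin{enumerate}
\item For each $\varepsilon>0$, almost all indices satisfy $|w_i-w|\le\varepsilon$.
\item $Q=o(m)$, $\ell\asymp wQ$ and $\nu Q\asymp dm$. In particular, $d=o(\nu)$.
\item For $b$ uniform on $U$, the law of $X(b)-w$ tends to the uniform law on $[0,1]$.
\item $\sum_{b\in U\setminus U_0}(w+X(b))=o(wQ)$.
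\end{enumerate}
\end{prop}

The differences of rows enter through the next lemma.

\begin{lem}\label{deep}
Fix $0<\vartheta<1$ and let $a=w_{\lceil\vartheta\nu\rceil}$. Then only $o(m)$ elements of $B$ satisfy $X(b)\ge a$.
\end{lem}

\begin{proof}
Put $Y=1$ if $\ell/m$ is bounded, and $Y=\ell/(5m)$ if $\ell/m\to\infty$. Then $T\lesssim\nu Y$ by \eqref{size}. Let $V=\{b\in B:X(b)\ge Y\}$ and $k_i=1+\fl{(Y-1)/(2w_i)}$, so that $k_iw_i\ge Y/3$.

Since $\sum_ib_iw_i\le T$, there is a fixed integer $R$ such that every $b\in B$ has $b_i<Rk_i$ for at least half of the indices. Reducing $b_i$ modulo $k_i$ maps $\{b\in V:b_i<Rk_i\}$ to the set $A_i$ of Proposition \ref{count}, and this map is at most $R$-to-one. If $|V|\gtrsim m$, that proposition applies with $r\gtrsim\nu$ and gives $E\gtrsim Ym\nu\gtrsim\nu\ell$. This contradicts Proposition \ref{small}, so $|V|=o(m)$.

It remains to exclude $a<Y$, which can only happen when $Y=\ell/(5m)$. If $w_i\le Y$, each line of $B$ in direction $i$ consists of an initial part in $V$ and at most $2Y/w_i$ further points. Together with \eqref{left}, this gives
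\[
\frac{\ell-E_i}2\le\sum_bb_iw_i\le\sum_{b\in V}b_iw_i+2Ym=\sum_{b\in V}b_iw_i+\frac{2\ell}5.
\]
Summing over $i\le\lceil\vartheta\nu\rceil$ yields $\vartheta\nu\ell/10\le E/2+T|V|=o(\nu\ell)$, a contradiction.
\end{proof}

For the rest of this section let
\[
M=\{i:w/3\le w_i\le3w\},\qquad V=\{b\in U:X(b)\ge w/3\}.
\]
Let $S(b)=\{i\in M:b_i\ge1\}$ and $s(b)=|S(b)|\le d$. We rewrite \eqref{zhai} as
\begin{equation}\label{zhai2}
\sum_{b\in U}\sum_i\big(X(b^{(i)})-\{X(b)\}\big)=W-\frac{m-1}2<0,
\end{equation}
where the terms with $b\notin U$ vanish and have been omitted.

\begin{lem}\label{step}
Almost all indices lie in $M$. We have $Q\asymp|V|\asymp\ell/w=o(m)$ and $\sum_{X(b)>3w}X(b)=o(\ell)$. Almost all pairs $(b,i)\in V\times M$ satisfy $b+\be_i\in B\setminus U$.
\end{lem}

\begin{proof}
Give the pair $(b,i)\in U\times\{1,\ldots,\nu\}$ probability $\fl{X(b)}/(\nu\ell)$, so that $b$ and $i$ are independent. Consider
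\[
\rho(b,i)=\frac{\fl{X(b^{(i)})}+(a_i(b)-1)_+w_i}{\fl{X(b)}}.
\]
With $a$ as in Lemma \ref{deep} and $w_i\ge a$, we have $\sum_b(a_i(b)-1)_+\le\sum_{X(b)\ge a}b_i$. So the mean of $\rho\,1_{w_i\ge a}$ is at most $(E+o(mT))/(\nu\ell)=o(1)$. As $\vartheta$ is arbitrary, $\rho\to0$ in probability. But $\rho=1$ if $a_i(b)=0$, and $\rho\ge1/3$ if $a_i(b)\ge2$. Hence, with probability $1-o(1)$,
\[
b+\be_i\in B\qquad\text{and}\qquad w_i\le X(b)\le w_i+1+o(X(b)).
\]

By independence and the choice of $w$, it follows that $w\le X(b)\le3w$ and $i\in M$ with probability $1-o(1)$. This gives the bound on $\sum_{X(b)>3w}X(b)$, and also
\[
\ell/w\lesssim|\{b\in B:X(b)\ge w\}|\le|V|\le6\ell/w.
\]
So $|V|\asymp\ell/w=o(m)$ by Lemma \ref{deep}. The uniform law on $V\times M$ is bounded by a constant times our law. Hence $b+\be_i\in B$ for almost all pairs in $V\times M$.

Every term of \eqref{zhai2} is at least $-1$, and those with $b\in U\setminus V$ and $i\in M$ are at least $1$. Thus $|U\setminus V|\lesssim|V|$. Finally, at most $dQ=o(dm)$ pairs in $V\times M$ have $b+\be_i\in U$, whereas $\nu|V|\asymp dm$ by \eqref{size}.
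\end{proof}

\begin{lem}\label{two}
Almost all $b\in B$ satisfy $s(b)\ge\max(2,d/48)$.
\end{lem}

\begin{proof}
By \eqref{left}, any $o(\nu)$ indices contribute $o(mT)$ to $\sum_b\sum_ib_iw_i$. By \eqref{repeat}, $\sum_b\sum_i(b_i-1)_+w_i\le TQ=o(mT)$. So, for almost all $b$,
\begin{equation}\label{weight}
X(b)<1\qquad\text{and}\qquad\sum_{i\in S(b)}w_i=T-X(b)-o(T)\ge T/4.
\end{equation}
This gives $s(b)\ge d/48$, and we may assume that $d$ is bounded. Then $\nu Q\lesssim m$. At most $(\nu-|M|+d)Q=o(m)$ elements of $B$ have a non-zero coordinate outside $M$ or a coordinate larger than $1$. Among the others, at most $e$ have $s(b)\le1$. So we are done if $e=o(m)$.

If $e\gtrsim m$, then $Q$ is bounded. Every $b\in B$ with $|b|\ge2$ is a sum of two elements of $U$, so $m-e$ is bounded. Now $\ell\ge\fl{X(0)}+\fl{X(\be_1)}\ge\fl T+\fl{T/2}$ and $c\le m\fl T$. Hence $W\ge(m-O(1))\fl{T/2}$, contradicting $W\le o(m)$.
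\end{proof}

\begin{proof}[Proof of Proposition \ref{conc}]
Item (2) follows from Lemma \ref{step} and \eqref{size}. The same lemma gives $0\le X(b)-w_i<1$ for almost all $(b,i)\in V\times M$. So almost all of $V$ lies in $U_0$, and we may assume that the law of $w-w_i$ converges to a law $f$ on $[-1,1]$.

Choose $b$ uniformly among the elements satisfying the bound of Lemma \ref{two}, and then a uniform ordered pair $(i,j)$ of distinct elements of $S(b)$. Put $u=b-\be_i\in V$ and $v=u-\be_j$. Each value of $(u,i)$ has probability $\lesssim1/(dm)\asymp1/(\nu|V|)$. For fixed $u$, this probability is the same for all $i\in M\setminus S(u)$ with $u+\be_i\in B$, and such pairs form almost all of $V\times M$.

Hence, up to $o(1)$ in total variation, $i$ is uniform on $M$ and independent of $u$. When $i\notin S(u)$, the index $j$ is uniform on $S(u)$, so in the same sense $i$ is independent of $(v,j)$. By symmetry, $v,i,j$ are independent and $i,j$ are uniform, again up to $o(1)$.

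Now $X(b)=(X(v)-2w)+(w-w_i)+(w-w_j)$ tends in law to the uniform law on $[0,1]$. So this law equals $\zeta*f*f$ for a compactly supported law $\zeta$. Its Laplace transform $(\exp z-1)/z$ has only simple zeros, so the Laplace transform of $f$ has no zeros. Being entire of exponential type, it has the form $\exp(az)$ by Hadamard's theorem. Thus $f$ is a point mass, and $f=\delta_0$ because $w$ is the median. This proves (1).

The argument for \eqref{weight} now gives $s(b)w=T-X(b)+o(T)$ for almost all $b$. For bounded $T$ this contradicts the equidistribution of $X(b)$. So $T\to\infty$, and $s(b)=(1+o(1))T/w$ for almost all $b$. The pairs $(b,i)$ with $i\in S(b)$ correspond, through $u=b-\be_i$, to almost all of $V\times M$. It follows that $X(u)-w$ is asymptotically uniform on $[0,1]$ for $u$ uniform on $V$.

To prove (3), it remains to show that $|U\setminus V|=o(|V|)$. For almost all $(b,i)\in V\times M$, the term of \eqref{zhai2} is $X(b)-w_i-\{X(b)\}$. By the previous paragraph, the average of these terms tends to $\frac12-\frac12=0$. Thus $V$ contributes at least $-o(\nu|V|)$ to \eqref{zhai2}, while each element of $U\setminus V$ contributes at least $\nu-o(\nu)$. This proves (3). Finally, (4) follows from $|U\setminus U_0|=o(Q)$ and Lemma \ref{step}.
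\end{proof}

\section{Proof of the main theorem in large embedding dimension}\label{SecLarge}

In this section we show that Proposition \ref{conc} forces $W\ge m/6$.

Fix a small $\eta>0$, and then $\varepsilon>0$ sufficiently small in terms of $\eta$. The letter $C$ denotes constants independent of $\eta$ and $\varepsilon$, while $C_\eta$ may depend on $\eta$. All statements hold far enough along the sequence. Let
\[
N=\{i:|w_i-w|\le\varepsilon\},\qquad\nu'=|N|,\qquad\nu''=\nu-\nu'=o(\nu).
\]
We now write $S(b)=\{i\in N:b_i\ge1\}$, $s(b)=|S(b)|\le d$ and $R(b)=\sum_{i\in N}(b_i-1)_+$. We also put
\[
\cE=\{(b,i)\in U\times N:b+\be_i\notin B\},\qquad E_N=\sum_{i\in N}E_i,\qquad\Lambda=\varepsilon E_N+\sqrt\varepsilon\,m.
\]
Note that $E_N\ge\sum_{(b,i)\in\cE}\fl{X(b)}\ge|\cE|$.

Apply Proposition \ref{count} with $I=N$, $Y=1$ and $k_i=1$. Here $r\ge(\nu'-d)Q/m\gtrsim d$, so $dQ\le C(E_N+Q)$ and $\varepsilon dQ\le C\Lambda$. By Proposition \ref{conc}(3), at most $C\varepsilon Q$ elements of $U$ have $\{X\}$ in a given arc of length $4\varepsilon$. Using the map $b\mapsto b-\be_i$ as in \eqref{repeat}, we obtain for every real $a$
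\begin{equation}\label{errors}
\varepsilon\sum_bR(b)+\sum_{\|X(b)-a\|\le\varepsilon}R(b)+d\,\big|\{b\in U:\|X(b)\|\le\varepsilon\}\big|\le C\Lambda.
\end{equation}

Let $F(t)$ be the proportion of $i\in N$ with $|w_i-w|>t$, and let $\sigma=\int_0^\infty F\le\varepsilon$ be the mean of $|w_i-w|$ on $N$. The weights are distinct multiples of $1/m$, so $m\sigma\to\infty$. By Lemma \ref{stair}(2),
\begin{equation}\label{riemann}
\sum_bF(\|X(b)-a\|)\le C\sigma m\qquad\text{for every real }a.
\end{equation}
The same holds if $F$ is defined with a weak inequality.

Finally, let
\[
p=\frac{\sum_{i\in N}w_i\kappa_{w_i}}{\sum_{i\in N}w_i},\qquad G_i=\sum_bb_iw_i\big(p(X(b))-\kappa_{w_i}(X(b))\big).
\]
On $[0,1)$ the function $p$ is non-decreasing with integral $1$. It satisfies $\frac12\le p\le2$ and $|p-1|\le2/w$, and $\sum_bp(X(b))=m$ by \eqref{hermite}. By \eqref{left}, $\sum_i(E_i-G_i)=\nu\ell-\sum_b(T-X(b))p(X(b))$. Substituting $T=\frac cm+1-\frac1m$, we get
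\[
W=\sum_i(E_i-G_i)+\sum_b\Big(1-\frac1m-\{X(b)\}\Big)p(X(b))+\sum_b\fl{X(b)}\big(1-p(X(b))\big).
\]
The second sum is at least $(m-1)/4$, and the third is $O(\ell/w)=o(m)$. Therefore
\begin{equation}\label{master}
W\ge\frac m5+\sum_i(E_i-G_i).
\end{equation}
We first dispose of the indices outside $N$.

\begin{lem}\label{far}
Uniformly for $j\notin N$, we have $E_j-G_j\ge\varepsilon^2Q/2$ and $\sum_b(b_j-1)_+w_j=o(wQ)$. If $w_j>w+1$, then also $\sum_bb_jw_j=o(wQ)$.
\end{lem}

\begin{proof}
Let $U_j=\{b\in U_0:b+\be_j\notin U\}$. If $b\in U_0\setminus U_j$, then $b+\be_j\in U\setminus U_0$. So Proposition \ref{conc}(4) holds with $U_j$ in place of $U_0$, uniformly in $j$. On $U_j$ we have $a_j(b)\le1$, and $a_j(b)=0$ if $w_j>w+1$. Since $b_j$ and $a_j(b)$ have the same distribution on $B$ and $a_j(b)w_j\le X(b)$, the last two claims follow.

By \eqref{left}, $E_j-G_j=\sum_{b\in U}g(b)$, where
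\[
g(b)=\fl{X(b)}-w_j\sum_{k=1}^{a_j(b)}p(X(b)-kw_j)\ge-1-\frac{2X(b)}w.
\]
Thus $U\setminus U_j$ contributes at least $-o(Q)$. Put $\Delta=w_j-w$. For $b\in U_j$ and $y=X(b)-w$,
\[
g(b)\ge\fl{w+y}-w_j\,p(y-\Delta)\,1_{0\le y-\Delta<1}.
\]
We average the right side using Proposition \ref{conc}(3). If $w\to\infty$, the average is at least $\varepsilon w/2$, because $|\Delta|>\varepsilon$. If $w$ is bounded, the right side has uniformly bounded variation in $y$, so its average is $w-w_j\int_Jp+o(1)$, with $J=[0,1)\cap[-\Delta,1-\Delta)$.

If $\Delta<-\varepsilon$ or $\Delta\ge1$, then $w-w_j\int_Jp\ge\varepsilon$. If $\varepsilon<\Delta<1$, then $\int_Jp\le1-\Delta$ by monotonicity, and $w-(w+\Delta)(1-\Delta)\ge\Delta^2\ge\varepsilon^2$.
\end{proof}

Next we show that $S(b)$ is evenly spread over $N$, up to an error controlled by $\cE$. The argument is in the spirit of Stein's method, cf.\ \cite{Ch}.

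A \emph{segment} is an initial or final subset of $N$, possibly empty. For a segment $I$ put
\[
f_I=|I|/\nu',\qquad g_I=\min(f_I,1-f_I),\qquad Z_I(b)=f_Is(b)-|S(b)\cap I|.
\]
Define
\[
D(b)=\max_I\big((1+f_I)Z_I(b)-10\eta dg_I\big)\ge0.
\]
In particular, $Z_I(b)\le D(b)+10\eta dg_I$ for every segment.

\begin{lem}\label{stein}
Let $\chi:\R\to(0,1]$ be such that $\log\chi$ is Lipschitz with constant $1/\sqrt\varepsilon$. Then
\[
\sum_b\chi(X(b)+w)D(b)\le\exp(\eta)\sum_{(b,i)\in\cE}\chi(X(b))+C_\eta\sum_b\chi(X(b)+w).
\]
\end{lem}

\begin{proof}
Let $\cI$ be the family of segments of size $\fl{k\nu'/d}$, for $0\le k\le d$. For $I\in\cI$ put
\begin{gather*}
\psi_I(i)=(1+f_I)(f_I-1_{i\in I})\in[-1,2],\qquad\tau_I=5\eta dg_I,\\
y_I(b)=\sum_{i\in S(b)}\psi_I(i)-2\tau_I,\qquad q_I(b)=\frac{\exp(\eta y_I(b)/8)}{\sum_{J\in\cI}\exp(\eta y_J(b)/8)}.
\end{gather*}
Let $y^*=\max_{I\in\cI}y_I\ge0$. Every segment contains a member of $\cI$ whose density is smaller by at most $2/d$. Hence $D\le y^*+7$.

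Let $\Gamma(b,i)=\chi(X(b))\sum_Iq_I(b)\psi_I(i)$. Since $\sum_{i\in N}\psi_I(i)=0$, we have
\begin{equation}\label{flow}
\sum_b\sum_{i\in S(b)}\Gamma(b-\be_i,i)=-\sum_{(b,i)\in\cE}\Gamma(b,i)\le\sum_{(b,i)\in\cE}\chi(X(b)).
\end{equation}
Passing from $b$ to $b-\be_i$ changes each $y_I$ by at most $2$. So, if $\sqrt\varepsilon\le\eta/2$, the numbers $\chi(X(b-\be_i))q_I(b-\be_i)$ and $\chi(X(b)+w)q_I(b)$ differ by a factor of at most $\rho=\exp(\eta)$.

Let $P_+$ and $P_-$ be the sums of the positive and negative parts of $\psi_I$ over $S(b)$. Then $\min(P_+,P_-)\le2dg_I$. With $h(y)=\min(\rho y,y/\rho)$, we obtain
\[
P_+/\rho-\rho P_-\ge h\big(P_+-P_--(\rho^2-1)\min(P_+,P_-)\big)\ge h(y_I+\tau_I).
\]
Thus the left side of \eqref{flow} is at least $\sum_b\chi(X(b)+w)\sum_Iq_I(b)h(y_I(b)+\tau_I)$. Since $q_I\le\exp(-\eta(y^*-y_I)/8)$,
\[
\sum_Iq_Ih(y_I+\tau_I)\ge\frac{y^*}\rho-\rho\sum_Iq_I(y^*-y_I-\tau_I)_+\ge\frac{y^*}\rho-\frac{8\rho}\eta\sum_I\exp(-\eta\tau_I/8).
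\]
The last sum is at most $C_\eta$, because $dg_I\ge\min(k,d-k)-1$. The lemma follows.
\end{proof}

Let $\xi=0$ if $w\le3/2$, and $\xi=1$ otherwise. We use Lemma \ref{stein} with $\chi=1$ and with
\[
\chi_0(y)=\exp\Big(-\frac{\operatorname{dist}(y,\{2,3,\ldots\})}{\sqrt\varepsilon}\Big),\qquad\chi_1(y)=\exp\Big(-\frac{|y-w-\xi|}{\sqrt\varepsilon}\Big).
\]
Put $\Sigma_k=\sum_{(b,i)\in\cE}\chi_k(X(b))$. By Lemma \ref{stair}(2), $\sum_b\chi_k(X(b)+w)\le C\sqrt\varepsilon\,m$. For $1\le y<2$, one of $\chi_0(y),\chi_1(y)$ is at most $\exp(-1/(4\sqrt\varepsilon))$. Hence $(1-\eta/2)\fl y\ge(1-\eta)\chi_0(y)+\chi_1(y)/4$ for all $y\ge1$, and so
\begin{equation}\label{budget}
E_N\ge(1-\eta)\Sigma_0+\frac14\Sigma_1+\frac\eta2E_N.
\end{equation}

\begin{lem}\label{gain}
We have $\sum_{i\in N}G_i\le(1-\eta)\Sigma_0+C\eta\,d\sigma m+C_\eta\Lambda$.
\end{lem}

\begin{proof}
Fix $b$, and put $x=X(b)$ and $K_i=\fl{\{x\}+w_i}$. Let $\bar K$ and $\bar w$ be the means of $K_i$ and $w_i$ over $N$. The contribution of $b$ to $\sum_{i\in N}G_i$ is
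\[
\sum_{i\in N}b_i\big((\bar K-K_i)+p(x)(w_i-\bar w)\big).
\]
Call $b$ \emph{split} if $K_i$ is not constant on $N$. In that case $x+w$ is within $\varepsilon$ of an integer, which is at least $2$ because all weights exceed $1$. By \eqref{errors}, replacing $b_i$ by $1_{i\in S(b)}$ for all $b$ changes the total by at most $C\Lambda$.

With $I_t=\{i\in N:w_i\le t\}$, we have
\[
\sum_{i\in S(b)}(w_i-\bar w)=\int_{w-\varepsilon}^{w+\varepsilon}Z_{I_t}(b)\,dt\le2\varepsilon D(b)+10\eta d\sigma .
\]
By Lemma \ref{stein} with $\chi=1$, these terms contribute at most $C\eta\,d\sigma m+C_\eta\Lambda$ in total.

If $b$ is split, $K_i$ takes two consecutive values, the larger one on a final segment $I$. Then $\sum_{i\in S(b)}(\bar K-K_i)=Z_I(b)$. We claim that
\[
Z_I(b)\le(1-4\eta)D(b)+14\eta dg_I.
\]
For $f_I\ge1/2$ this follows from the factor $1+f_I$ in the definition of $D$. For $f_I<1/2$, combine $Z_I\le D+10\eta dg_I$ with $Z_I\le dg_I$.

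Now $g_I$ is at most the proportion of $i\in N$ with $|w_i-w|\ge\|x+w\|$, and $\chi_0(x+w)\ge\exp(-\sqrt\varepsilon)$. By \eqref{riemann} and Lemma \ref{stein}, the sum of $Z_I(b)$ over the split elements is at most
\[
(1-4\eta)\exp(\eta+\sqrt\varepsilon)\,\Sigma_0+C_\eta\Lambda+C\eta\,d\sigma m.
\]
The coefficient of $\Sigma_0$ is at most $1-\eta$, as required.
\end{proof}

It remains to pay for the term $d\sigma m$. We do so by exchanging one generator for another in the elements with $X(b)$ close to $\xi$.

\begin{lem}\label{edge}
We have $d\sigma m\le C\Sigma_1+C_\eta\Lambda+o(E_N+\nu''Q)$.
\end{lem}

\begin{proof}
Let $t_b=|X(b)-\xi|$ and $B'=\{b\in B\setminus U:t_b\le\varepsilon\}$. We estimate
\[
\Theta=\sum_{b\in B'}F(t_b)\big(s(b)-10\eta d\big)
\]
from both sides.

\emph{Lower bound.} Let $s'(b)$ be the number of $j\notin N$ with $b_j\ge1$ and $w_j\le w+1$. For $b\notin U$,
\[
T/2\le\sum_ib_iw_i\le2w\big(s(b)+R(b)+s'(b)\big)+R'(b),
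\]
where $R'(b)$ is the remaining weight of the indices outside $N$. By Lemma \ref{far}, $\sum_bR'(b)=o(w\nu''Q)$. Thus $s(b)\ge d/16-R(b)-s'(b)-R'(b)/w$. Moreover, $d\sum_{B'}F(t_b)\ge d\sigma m/2-C\Lambda$ by Lemma \ref{stair}(2) and \eqref{errors}.

To control $s'$, note that at least half of the $i\in N$ satisfy $|w_i-w|\le2\sigma$. Adding these $\be_i$ to the elements of $U$ gives, for every real $a$,
\[
\frac{\nu'}2\sum_{b\in U}F(|X(b)-a|)\le|\cE|+d\sum_bF\big((|X(b)+w-a|-2\sigma)_+\big)\le E_N+Cd\sigma m,
\]
where the last step uses Lemma \ref{stair}(2). Take $a=w_j+\xi$ and sum over the $o(\nu)$ indices $j\notin N$. We get $\sum_{B'}F(t_b)s'(b)=o(E_N+d\sigma m)$. With \eqref{errors}, and $\eta$ small, it follows that
\[
\Theta\ge\frac{d\sigma m}{64}-C\Lambda-o(E_N+\nu''Q).
\]

\emph{Upper bound.} Call $(u,j)\in U\times N$ \emph{bad} if $X(u+\be_j)$ lies in $[-2\varepsilon,0)$ when $\xi=0$, or in $(1,1+2\varepsilon]$ when $\xi=1$. A bad pair has $\chi_1(X(u))\ge1/2$. If it is not in $\cE$, then $\xi=1$, and $(u+\be_j,i)\in\cE$ for all $i\in N$ because $w>3/2$. So there are at most $2\Sigma_1+d|\cE|/\nu'=2\Sigma_1+o(E_N)$ bad pairs.

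For $b\in B'$ consider the segments
\[
I^\pm=\{i\in N:\pm(w_i-w)>t_b\},\qquad J^\pm=\{i\in N:\pm(w_i-w)\ge0\}.
\]
Then $f_{I^+}+f_{I^-}=F(t_b)$ and $f_{J^\pm}\ge1/3$. If $\xi=0$, consider the products $I^-\times J^+$ and $J^-\times I^+$. If $\xi=1$, consider $I^+\times J^-$ and $J^+\times I^-$. Whenever $(i,j)$ lies in one of these products and $i\in S(b)$, the pair $(b-\be_i,j)$ is bad.

Every segment satisfies $|S(b)\cap I|\ge f_I(s(b)-10\eta d)_+-D(b)$. So, counting the two products separately, $b$ yields at least
\[
\nu'\Big(\tfrac13F(t_b)\big(s(b)-10\eta d\big)-2D(b)\Big)
\]
such triples $(b,i,j)$. Each bad pair arises at most $2\nu'$ times. Finally, $\sum_{B'}D(b)\le C\Sigma_1+C_\eta\Lambda$ by Lemma \ref{stein}. Hence $\Theta\le C\Sigma_1+C_\eta\Lambda+o(E_N)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Combining \eqref{master} and \eqref{budget} with Lemmas \ref{far}, \ref{gain} and \ref{edge}, we obtain
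\[
W\ge\Big(\frac15-C_\eta\sqrt\varepsilon\Big)m+\Big(\frac14-C\eta\Big)\Sigma_1+\Big(\frac\eta2-C_\eta\varepsilon-o(1)\Big)E_N+\Big(\frac{\varepsilon^2}2-o(1)\Big)\nu''Q.
\]
Choose $\eta$ with $C\eta<1/4$, and then $\varepsilon$ small. It follows that $W\ge m/6$ eventually, contradicting $W\le o(m)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For fixed $e$, the bound $m\le(T+1)^\nu$ shows that only finitely many semigroups have $c/m$ below a given number. So (1) follows from the two parts of Theorem \ref{main}. If $W\le K$, then (1) bounds $m$, hence $e$, and Theorem \ref{main}(2) bounds $c$. This proves (4).

If $e=1$ then $W=0$, and if $e=2$ then $c=2\ell$ by Sylvester's formula. If $e=m$, counting the multiples of $m$ below $c$ gives $m\ell\ge c$. Equality holds only when these are the only elements of $H$ below $c$ and $m$ divides $c$, which is the family in (3). Hence (2) and (3) follow from (1).
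\end{proof}

\appendix
\section{Examples}

The following examples concern the hypotheses and the constant in Theorem \ref{main}.

\begin{ex}
The semigroups $\langle m,m+1\rangle$ and $\langle m,km+1,\ldots,km+m-1\rangle$ have $W=0$. Thus neither $e\ge3$ nor $e<m$ can be dropped from Corollary \ref{cor}(1) and (4).
\end{ex}

\begin{ex}
Let $A\subseteq\{0,\ldots,m-2\}$ satisfy $A+A\supseteq\{0,\ldots,m-1\}$, and let $H$ be generated by $m+A$. Then $e=|A|$, $c=2m$ and $\ell=|A|+1$, so $W=|A|^2+|A|-2m$. Theorem \ref{main}(1) gives $|A|^2+|A|\ge(2+\gamma)m$ for large $m$. This recovers, without its explicit constant, Rohrbach's theorem \cite{R} that the counting bound for additive bases of order two is not asymptotically sharp. Any explicit value of $\gamma$ would give a bound for that problem.
\end{ex}

\begin{thebibliography}{EMMNSW26}

\bibitem[BGOW20]{BGOW} W. Bruns, P. Garc\'ia-S\'anchez, C. O'Neill, D. Wilburne, \textit{Wilf's conjecture in fixed multiplicity}, Internat. J. Algebra Comput. \textbf{30} (2020), 861--882.

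\bibitem[C07]{Ch} S. Chatterjee, \textit{Stein's method for concentration inequalities}, Probab. Theory Related Fields \textbf{138} (2007), 305--321.

\bibitem[CMM26]{CMM} T. Chatterjee, S. Mandal, Mohan, \textit{Wilf's conjecture revisited: Ap\'ery-set criteria and further sufficient conditions}, arXiv:2612.02495 (2026).

\bibitem[D19]{D} M. Delgado, \textit{Conjecture of Wilf: a survey}, arXiv:1902.03461 (2019).

\bibitem[DEF25]{DEF} M. Delgado, S. Eliahou, J. Fromentin, \textit{A verification of Wilf's conjecture up to genus 100}, J. Algebra \textbf{664} (2025), 150--163.

\bibitem[E18]{E18} S. Eliahou, \textit{Wilf's conjecture and Macaulay's theorem}, J. Eur. Math. Soc. \textbf{20} (2018), 2105--2129.

\bibitem[E20]{E20} S. Eliahou, \textit{A graph-theoretic approach to Wilf's conjecture}, Electron. J. Combin. \textbf{27} (2020), P2.15.

\bibitem[EMMNSW26]{EMMNSW} K. Eto, N. Matsuoka, A. Moscariello, T. Numata, A. Sammartano, K. Watanabe, \textit{The structure of almost symmetric almost complete intersection numerical semigroups}, arXiv:2609.24880 (2026).

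\bibitem[FFZ98]{FFZ} C. M. Fiduccia, R. W. Forcade, J. S. Zito, \textit{Geometry and diameter bounds of directed Cayley graphs of abelian groups}, SIAM J. Discrete Math. \textbf{11} (1998), 157--167.

\bibitem[FGH87]{FGH} R. Fr\"oberg, C. Gottlieb, R. H\"aggkvist, \textit{On numerical semigroups}, Semigroup Forum \textbf{35} (1987), 63--83.

\bibitem[HRW18]{HRW} M. Hellus, A. Rechenauer, R. Waldi, \textit{Variants on a question of Wilf}, arXiv:1804.06141 (2018).

\bibitem[KV83]{KV} V. A. Kaimanovich, A. M. Vershik, \textit{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem[LW49]{LW} L. H. Loomis, H. Whitney, \textit{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. \textbf{55} (1949), 961--962.

\bibitem[Ma26]{Ma} M. F. Marashdeh, \textit{An upper bound for the type of a numerical semigroup, and a reduction of Wilf's conjecture}, arXiv:2608.12531 (2026).

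\bibitem[Mo16]{Mo} A. Moscariello, \textit{On the type of an almost Gorenstein monomial curve}, J. Algebra \textbf{456} (2016), 266--277.

\bibitem[MS15]{MS} A. Moscariello, A. Sammartano, \textit{On a conjecture by Wilf about the Frobenius number}, Math. Z. \textbf{280} (2015), 47--53.

\bibitem[P26]{P} \textit{A proof of Wilf's conjecture and its equality case for (almost) every numerical semigroup}, preprint, arXiv:2612.15621 (2026).

\bibitem[R37]{R} H. Rohrbach, \textit{Ein Beitrag zur additiven Zahlentheorie}, Math. Z. \textbf{42} (1937), 1--30.

\bibitem[S12]{S} A. Sammartano, \textit{Numerical semigroups with large embedding dimension satisfy Wilf's conjecture}, Semigroup Forum \textbf{85} (2012), 439--447.

\bibitem[W78]{W} H. S. Wilf, \textit{A circle-of-lights algorithm for the ``money-changing problem''}, Amer. Math. Monthly \textbf{85} (1978), 562--565.

\bibitem[Z11]{Z11} A. Zhai, \textit{An asymptotic result concerning a question of Wilf}, arXiv:1111.2779 (2011).

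\bibitem[Z13]{Z13} A. Zhai, \textit{Fibonacci-like growth of numerical semigroups of a given genus}, Semigroup Forum \textbf{86} (2013), 634--662.

\end{thebibliography}
\end{document}
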